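# Absence of nodes in the energy spectrum of weakly coupled antiferromagnetic Heisenberg ladders

Claude

*Autonomous unpublished manuscript*

**Abstract.** Coupled spin-1/2 Heisenberg ladders are studied without a mean-field approximation. For $J_\perp\ge J$, the isotropic point included, we prove that the energy gap survives every sufficiently weak inter-ladder interaction. The interaction may have any sign, range and geometry. The incommensurate nodes predicted by bond-mean-field theory are therefore absent at weak coupling, and the low-field magnetization is exponentially small at low temperature. The proof gives a general result: in any dimension, a gapped bipartite Heisenberg antiferromagnet in zero field is stable under arbitrary few-spin perturbations, up to a strength polynomial in its gap.

---

In compounds such as SrCu$_2$O$_3$, two-leg spin ladders are tied together by a weak, often frustrated, exchange. We describe such an array of $N$ spins 1/2 by $H_0+V$, where

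$$H_0=\sum_{\rm ladders}\Big[J_\perp\sum_r{\bf S}_{r,1}\cdot{\bf S}_{r,2}+J\sum_{r}\sum_{l=1,2}{\bf S}_{r,l}\cdot{\bf S}_{r+1,l}\Big],\qquad V=\sum_{|X|\le k}V_X. \tag{1}$$

The ladders have open ends, and their number and lengths are arbitrary. Each $V_X$ is a Hermitian operator on a set $X$ of at most $k$ spins, which need not be close together. The strength of $V$ is $v=\max_x\sum_{X\ni x}\|V_X\|$.

Azzouz, Dumoulin and Benyoussef [1] took for $V$ a nearest-neighbor exchange $J'_\perp$. At $J_\perp=J$, their bond-mean-field theory gave incommensurate nodes and a susceptibility linear in $T$ for weak $J'_\perp$. Another mean-field theory [2] closes the gap only at $J'_\perp=0.25J_\perp$, and Ref. [1] left open whether the true threshold is zero. Quantum Monte Carlo later gave about $0.314J$ [3].

Rigorous work has stayed far from this regime. The standard stability theorems [4] start from product or frustration-free states, which here means $J\ll J_\perp$. Using the method of the recent proof of the Haldane gap [5], Lu certified a gap for one ladder at $J_\perp=4J$ [6], and Grover for the bilayer at $J_\perp\ge10J$ [7]. That method needs a Hermitian spatial transfer matrix, which a general $V$ does not have. Gap bounds from the Lee–Yang theorem [8] need a nonzero staggered field and do not allow frustration.

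Our main result is the following.

**Theorem 1.** *There are constants $\gamma>0$ and $c_k>0$ such that, if $0<J\le J_\perp$ and $v\le c_kJ_\perp$, then for all $\beta>0$*

$${\rm Tr}\,e^{-\beta(H_0+V-E_0)}\le\big(1+e^{-\beta\gamma J_\perp}\big)^N, \tag{2}$$

*where $E_0$ is the ground-state energy. In particular, the ground state is unique and the gap is at least $\gamma J_\perp$.*

The argument extends beyond ladders. Call a *unit* a spin-1/2 Heisenberg antiferromagnet on a finite connected bipartite graph with equal sublattices. We require $\sum_yJ_{xy}\le1$, and at most $C_0R^d$ sites in any ball of radius $R\ge1$. The ground state $\psi_0$ of a unit is a unique singlet obeying the Marshall sign rule [9]. We say that its spin gap is at least $\Delta$ if every $S^z_x\psi_0$ contains only excitation energies $\ge\Delta$.

**Theorem 2.** *Let $H_0$ be a sum of decoupled units with spin gaps at least $\Delta\in(0,1]$. If $v\le c\Delta^{k(d+1)}$, then (2) holds with $\gamma J_\perp$ replaced by $c\Delta^{d+1}$. Here $c>0$ depends only on $k$, $d$ and $C_0$.*

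Constants $c,C$ below never depend on the size of the system. We use exponential clustering [10] in the form

$$\big|\langle A\,e^{-t(H-E_0)}B\rangle-\langle A\rangle\langle B\rangle\big|\le C|X||Y|\,\|A\|\|B\|\,e^{-c\Delta({\rm dist}(X,Y)+t)} \tag{3}$$

for $t\ge0$ and $A,B$ supported in $X,Y$. Its proof uses the gap only through the condition that $(B-\langle B\rangle)\psi_0$ and $(B-\langle B\rangle)^\dagger\psi_0$ contain no excitation energy below $\Delta$.

We begin with two preparatory bounds for a single ladder $H$ of $L$ rungs. Set $J_\perp=1$, and allow couplings $0<J_r\le J\le1$ between rungs $r$ and $r+1$. A rotation of one sublattice about $z$ makes all off-diagonal elements negative.

A rung is *polarized* if $m_r=S^z_{r,1}+S^z_{r,2}\ne0$. Otherwise it carries a pseudospin $D_r=S^z_{r,1}-S^z_{r,2}=\pm1$. As in the squeezed-space picture [11], we number the pseudospins $j=1,2,\dots$ from the left. We put $\sigma_j=(-1)^jD$ and let $\tau_j$ flip $\sigma_j$.

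The exchange of the two legs is the symmetry $\prod_j\tau_j$. Under it $\psi_0$ is even and $D_r\psi_0$ is odd. Let $E_-$ be the lowest odd energy with total $S^z=0$, and let the diagonal operator $\ell$ be the length of the longest run of unpolarized rungs.

**Lemma 1.** *$E_-$ is at least the lowest eigenvalue of $H+\mu$, where $\mu=1-J\cos[\pi/(\ell+1)]$. Hence $E_--E_0\ge1-J$.*

*Proof.* The terms of $H$ that conserve all $m_r$ are a function of the $m_r$ plus the Ising chain

$$K=-\tfrac12\sum_j\tau_j-\tfrac12\sum_jI_j\sigma_j\sigma_{j+1}.$$

Here $I_j=J_r$ if the two pseudospins sit on rungs $r$ and $r+1$, and $I_j=0$ if they are not adjacent. The other terms have amplitude $-J_r/2$. They move a pseudospin past a polarized rung, or replace two adjacent, oppositely polarized rungs by two pseudospins in the state $\Phi=|{++}\rangle+|{--}\rangle$, or do the reverse.

Let $|e\rangle$ have no polarized rung and all $\tau_j=1$. Expanding $e^{-\beta H}$ in these other terms gives a sum over histories of the $m_r$, with positive weights. Each history defines an operator $\mathcal U$ on the pseudospins.

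Fix a history and introduce the Jordan–Wigner operators $A_j=\tau_1\cdots\tau_{j-1}\sigma_j$ and $B_j=A_j\tau_j$. They anticommute, and they satisfy $A_j^2=-B_j^2=1$, $\tau_j=A_jB_j$ and $\sigma_j\sigma_{j+1}=B_jA_{j+1}$. Put

$$a_j(t)=\langle e|\mathcal U(\beta,t)A_j\,\mathcal U(t,0)\sigma_1|e\rangle,$$

and define $b_j(t)$ likewise with $B_j$. Between events,

$$\dot a_j=b_j-I_{j-1}b_{j-1},\qquad \dot b_j=a_j-I_ja_{j+1}.$$

A tridiagonal matrix of size at most $\ell$, with diagonal 1 and off-diagonal entries $-I_j/2$, is bounded below by $\mu$. Therefore $q=\sum_ja_jb_j$ obeys

$$\dot q\ge\mu(|a|^2+|b|^2)\ge2\mu|q|.$$

This is a continuous-time relative of Lis's bound on the Kac–Ward operator [12].

The events do not change $q$. Indeed, $\sigma_j\sigma_{j+1}\Phi=\tau_j\tau_{j+1}\Phi=\Phi$, so the amplitudes of all other pseudospins are continuous. A pair being created has $b_j=-a_{j+1}$ and $b_{j+1}=a_j$, and a pair being removed has both signs reversed. In either case the pair contributes zero.

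At $t=\beta$ we have $b=-a$, so $q(\beta)=-|a|^2$ and $q\le0$ at all times. At $t=0$ we have $a_1=-b_1=\langle e|\mathcal U|e\rangle$, and $a_j=b_j$ for $j>1$. Thus $|q(0)|\le\langle e|\mathcal U|e\rangle^2$, and

$$|a_1(\beta)|\le e^{-\int\mu\,dt}\,\langle e|\mathcal U|e\rangle .$$

Summing over histories gives

$$\langle e|\sigma_1e^{-\beta H}\sigma_1|e\rangle\le\langle e|e^{-\beta(H+\mu)}|e\rangle .$$

In the $\tau$ basis the off-diagonal elements of $H$ are nonpositive. They connect the whole odd sector: the polarized rungs can be removed in pairs, after which the terms $\sigma_j\sigma_{j+1}$ connect all odd states. By Perron–Frobenius, the basis state $\sigma_1|e\rangle$ overlaps the lowest odd state. Letting $\beta\to\infty$ proves the lemma. ∎

At $J=1$ we also need to know that long runs are rare.

**Lemma 2.** *If $J\ge0.98$ and all but at most two of the $J_r$ equal $J$, then $E_--E_0\ge c/\ln^2(2L)$.*

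*Proof.* Take an interval of $n$ rungs and let $P$ count its polarized rungs. A product of plaquette ground states gives the interval an energy at most $-0.99n+C$.

Write the Hamiltonian of the interval, up to end terms, as a sum of two-rung terms, sharing each rung equally. On two unpolarized rungs such a term is at least $-\frac14-\frac1{\sqrt2}>-0.96$. For a large enough constant $u$, adding $u(m_r^2+m_{r+1}^2)$ therefore makes it at least $-0.97$ on all states. Cutting out the interval costs a bounded energy, so

$$H-E_0\ge0.02n-2uP-C.$$

Let $\varphi\ge0$ be a normalized ground state of $H+\mu$, with energy $E\le E_0+2$, and put $F=e^{-sP}$ with $0\le s\le1$. The eigenvalue equation gives

$$\langle F\varphi|H+\mu-E|F\varphi\rangle=\tfrac12\sum_{\alpha\ne\alpha'}|H_{\alpha\alpha'}|(F_\alpha-F_{\alpha'})^2\varphi_\alpha\varphi_{\alpha'}\le Cns^2\|F\varphi\|^2,$$

because only $O(n)$ terms change $P$, each by at most 2.

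For large $n$ and all $s$ below a constant $s_0$, the mean of $P$ in the state $F\varphi$ is thus at least $cn$. That mean equals $-\frac12\partial_s\ln\|F\varphi\|^2$. Integrating up to $s_0$ shows that $P=0$ has probability at most $e^{-cn}$ in $\varphi$.

Choosing $n\simeq C\ln(2L)$ and summing over intervals, we find $\ell<n$ with probability at least $1/2$. Hence $E-E_0\ge\langle\varphi|\mu|\varphi\rangle\ge c/n^2$, and Lemma 1 applies. ∎

We now turn to the coupling between ladders, or between general units. Rotating one sublattice by $\pi$ about $y$ gives

$${\bf S}_x\cdot{\bf S}_y=\tfrac14-\tfrac12Q_{xy},\qquad Q=(|00\rangle+|11\rangle)(\langle00|+\langle11|).$$

Here $n_x=0,1$ counts deviations from the Néel state. We write $\hat n=\sum_xn_x$ and $s_x=1-2n_x$. A term $\lambda\hat n$ is then a staggered field, which serves only as an auxiliary complex variable. The global spin flip preserves $H_0$ and sends $\hat n$ to $N-\hat n$.

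A state is identified with the polynomial $\psi(z)=\sum_n\psi_n\prod_xz_x^{n_x}$. The Lee–Yang property [13] says that $1+\epsilon Q_{xy}$ with $\epsilon\ge0$, and $\xi^{n_x}$ with $|\xi|\le1$, preserve the absence of zeros in the open unit polydisc.

To check it for $Q$, normalize a zero-free polynomial $p(z,w)$ by $p(0,0)=1$. Its coefficients then have modulus at most 1, so $p(0,w)+\epsilon(1+p_{zw})$ has positive real part. Any point is moved to $z=0$ by the substitution $z\to(z+a)/(1+\bar az)$, $w\to(w-\bar a)/(1-aw)$, which commutes with $Q$ once denominators are cleared.

A general $V$ destroys this property, so we use a smaller class of polynomials, in the spirit of the barrier method [14]. Call an eigenvalue *dominant* if it is algebraically simple and its real part is strictly below that of all the others.

**Lemma 3.** *Let $0<\lambda_0\le1$ and $|{\rm Re}\,\lambda|\ge\lambda_0$. If $v\le c\lambda_0^k$, then $H_0+\lambda\hat n+V$ has a dominant eigenvalue, even for non-Hermitian $V$.*

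*Proof.* By the spin flip we may take ${\rm Re}\,\lambda\ge\lambda_0$. For $\psi$ with no zero in the closed polydisc, write $\psi=\psi^0+z_x\psi^1$ and $f_x=\psi^1/\psi^0$. Let $\rho$ be the maximum of $|f_x|$ over $x$ and over the polydisc.

Suppose that $\rho=e^{-\eta}$ with $\lambda_0/8\le\eta\le\lambda_0/4$. Then

$$|\partial_y\ln\psi|=\Big|\frac{f_y}{1+z_yf_y}\Big|\le\frac1\eta. \tag{4}$$

Since $\psi$ is affine in each variable, derivatives are exact finite differences. Taking steps of length $\eta$ into the polydisc and using $|\psi^1|\le|\psi^0|$, we get, for any set $Y$ of at most $k$ sites,

$$|\partial_Y\psi^0|+|\partial_Y\psi^1|\le C\eta^{-|Y|}|\psi^0|. \tag{5}$$

By the maximum principle we need only consider maxima $z^*$ with all $|z^*_y|=1$. At such a point put $f=f_x(z^*)$. The numbers $\kappa_y=z_y\partial_y\ln f_x$ are real and nonnegative there. We estimate the contributions to $d\ln|f|/dt$ under $\dot\psi=-(H_0+\lambda\hat n+V)\psi$.

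*i) The field* contributes $-{\rm Re}\,\lambda\,(1+\sum_y\kappa_y)$.

*ii) A bond not containing $x$* contributes at most zero. This follows from the Lee–Yang property, applied at each fixed $|z_x|<1/\rho$.

*iii) A bond $(x,y)$* contributes at most $2J_{xy}\eta(1+\kappa_y)$. To see this, rotate $z=z_x$ and $w=z_y$ by opposite phases so that $w^*=1$. With the other variables fixed, $\psi\propto(1+\alpha w)(1+zf_x(w))$. Put $u=1/(1+\alpha)$ and $\kappa=\kappa_y$. The variation $\delta\psi=Q\psi$ gives

$$\delta f/f=(f+f^{-1}-2)u+(1-f)(1+\kappa).$$

Evaluating $1-\partial_w\ln\psi$ at $w=1$, $z=\rho/f$ shows that

$$U\equiv u-\frac{\kappa\rho}{1+\rho}=\frac1{1+f_y}.$$

Since $|f_y|\le\rho$, the number $W=2\,{\rm Re}\,U-1$ satisfies $(1-\rho^2)|U|^2\le W\le\coth(\eta/2)$. With $f=\rho e^{i\phi}$ and $g=1-\cosh\eta\cos\phi$, we obtain

$${\rm Re}\frac{\delta f}{f}=-gW+2\sinh\eta\,\sin\phi\;{\rm Im}\,U+g\kappa\tanh\frac\eta2+(1+\kappa)\sinh\eta\,\cos\phi .$$

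The first term is at most $-(1-\cos\phi)W+\sinh\eta$. The second is at most $(1-\cos\phi)W+e^\eta\sinh\eta$, because $\sin^2\phi\le2(1-\cos\phi)$. The third is at most $\kappa\sinh\eta$. The total is therefore at most

$$(2+e^\eta+2\kappa)\sinh\eta\le4\eta(1+\kappa),$$

and the bond enters with weight $J_{xy}/2$.

*iv) A term $V_X$ with $x\in X$* contributes at most $C\eta^{1-k}\|V_X\|$, by (5).

*v) A term $V_X$ with $x\notin X$* contributes at most $C\eta^{1-k}\|V_X\|\sum_{y\in X}\kappa_y$. Its contribution is ${\rm Re}\,(V_Xp)(z^*)$, where

$$p=\frac{f\psi^0-\psi^1}{f\psi^0(z^*)}=\Big(1-\frac{f_x}{f}\Big)\frac{\psi^0}{\psi^0(z^*)}.$$

For $y\in X$ set $z_y=z_y^*(1-\epsilon\eta\omega_y)$ with $\epsilon=\pi/(8k)$. As a polynomial in $\omega$, $p$ is multi-affine, vanishes at 0, and has linear coefficients $\epsilon\eta\kappa_y$.

For $|\omega_y|\le1$ and $|\arg\omega_y|\le3\pi/8$, the point $z$ lies in the polydisc. There the first factor of $p$ has nonnegative real part, and by (4) the argument of the second is at most $\pi/8$ in modulus. Hence $p$ takes values in the closed sector $|\arg p|\le5\pi/8$.

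Every coefficient of such a polynomial is at most a constant, depending on $k$, times the largest linear one. Otherwise, by normalizing and passing to a limit, we would get a nonzero polynomial with values in the same sector and with lowest homogeneous part of degree at least 2. That part is nonzero at some positive point. Shrinking this point and rotating it through $|\arg|\le3\pi/8$ sweeps an angle of at least $3\pi/2$, which does not fit in the sector.

It follows that $|\partial_Yp(z^*)|\le C\eta^{1-|Y|}\sum_{y\in X}\kappa_y$ for $Y\subset X$, which gives the stated bound.

Adding *i)* to *v)*, we find for the right derivative of $\rho$

$$\frac{d\ln\rho}{dt}\le\max_{x,z^*}\Big(1+\sum_y\kappa_y\Big)\big(-\lambda_0+2\eta+Cv\eta^{1-k}\big)\le-\frac{\lambda_0}4 .$$

No zero can enter the polydisc while $\rho$ stays bounded away from 1, because (4) then bounds $\max|\psi|/\min|\psi|$.

The set $\{\psi(0)=1,\ \rho<e^{-\lambda_0/8}\}$ is bounded and open. It is connected, as one sees by shrinking $z$. Evolution for unit time, followed by normalization, maps it holomorphically into its compact subset $\rho\le e^{-\lambda_0/4}$. By the Earle–Hamilton theorem [15], the map has a fixed point at which its derivative has spectral radius below 1. The fixed point is an eigenvector, with eigenvalue $E_0$ say, and the derivative has eigenvalues $e^{-(E_j-E_0)}$, $j\ge1$. Thus $E_0$ is dominant. ∎

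To reach zero field we use subharmonicity, as Penrose and Lebowitz did for classical correlations [16]. Order the eigenvalues of a holomorphic family of matrices $\mathcal H$ by real part. The sum $\sum_{j=0}^i{\rm Re}\,E_j$ is minus the logarithm of the spectral radius of the $(i+1)$-th exterior power of $e^{-\mathcal H}$. It is therefore superharmonic [17]. Consequently

$$g_i=\sum_{j=1}^i{\rm Re}\,(E_j-E_0)$$

is superharmonic wherever $E_0$ is holomorphic.

Let $\nu_i$ be the sum of the $i$ smallest nonzero eigenvalues of $\hat n$, counted with multiplicity. Under the hypothesis of Lemma 3, the function $g_i-\nu_i({\rm Re}\,\lambda-\lambda_0)$ is superharmonic for ${\rm Re}\,\lambda>\lambda_0$ and nonnegative on the boundary line. It is also bounded at fixed $N$, since we are dealing with a fixed perturbation of the diagonal matrix $\lambda\hat n$. So it is nonnegative. Taking $\lambda_0=|{\rm Re}\,\lambda|/2$ and using the spin flip gives

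$$g_i\ge\tfrac12\nu_i|{\rm Re}\,\lambda|\qquad\text{if }|{\rm Re}\,\lambda|\le1\text{ and } v\le c|{\rm Re}\,\lambda|^k. \tag{6}$$

It remains to cross the imaginary axis. For space-time points $1=(x,t)$ and $2=(y,t')$ of one unit $H$, let $R_{12}={\rm dist}(x,y)+|t-t'|$ and $G_{12}=\langle s_xe^{-|t-t'|(H-E_0)}s_y\rangle$.

**Lemma 4.** *Suppose that $G_{12}\le A_0w_{12}^2$, where $w_{12}=(1+R_{12}/\xi)^{-d-2}$ and $A_0,\xi\ge1$. Then $H+i\theta\hat n$ has a dominant eigenvalue for $|\theta|<\theta_*=cA_0^{-1/2}\xi^{-d-1}$.*

The Ising counterpart is the gap in the Lee–Yang zeros above the critical temperature [18].

*Proof.* Let $N$ be the size of the unit, and put

$$Z(\lambda)=\langle\psi_0|e^{-\beta[H+\lambda(\hat n-N/2)]}|\psi_0\rangle .$$

The state $\psi_0$ is a limit of multiples of $e^{-tH}|0\rangle$. The Lee–Yang property, the Trotter formula and Hurwitz's theorem therefore give $Z\neq0$ for ${\rm Re}\,\lambda>0$. The spin flip gives the same for ${\rm Re}\,\lambda<0$.

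Now put $\lambda=i\theta$, and consider the largest interval around $\theta=0$ on which $Z\ne0$. Insert factors $1+iu_js_j$ at three space-time points $j=1,2,3$. The resulting polynomial in the $u_j$ has no zero when all ${\rm Im}\,u_j<0$, by the same argument. Its coefficients are real, as is $Z$, by spin flip combined with complex conjugation.

A real polynomial $p_0+p_1u_1+p_2u_2+p_{12}u_1u_2$ with this property has $p_1p_2-p_0p_{12}\ge0$, as one sees by solving for $u_1$. This is the Rayleigh inequality [19]. Let $G_{12}(\theta)$ and $G_{123}(\theta)$ be the connected correlations in the imaginary field. Applied at real $u_3$, the inequality reads

$$G_{12}+i\,b\,G_{123}+b^2G_{13}G_{23}\ge0,\qquad b=\frac{u_3}{1+iu_3\langle s_3\rangle}\in\mathbb R .$$

Hence

$$G_{12}\ge0,\qquad |G_{123}|\le2\sqrt{G_{12}G_{13}G_{23}}. \tag{7}$$

We have $\partial_\theta G_{12}=\frac i2\int_3G_{123}$, where $\int_3$ sums over the site and integrates over the time of point 3. One of $R_{13},R_{23}$ is at least $R_{12}/2$, so $\int_3w_{13}w_{23}\le C\xi^{d+1}w_{12}$. By (7), $A(\theta)=\sup G_{12}/w_{12}^2$ obeys

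$$|A'|\le C\xi^{d+1}A^{3/2}.$$

Thus $A\le4A_0$ for $|\theta|<\theta_*$. Then $\partial_\theta^2\ln Z=-\frac14\int_1\int_2G_{12}$ stays bounded, and $Z$ cannot reach zero.

For every $\beta$, $Z$ therefore has no zero in the plane slit along $\{i\theta:|\theta|\ge\theta_*\}$. The real part of $\beta^{-1}\ln Z$ is locally bounded above, uniformly in $\beta$. For small real $\lambda$, the function $\lambda N/2-\beta^{-1}\ln Z$ tends to the ground-state energy of $H+\lambda\hat n$. By Vitali's theorem it converges on the whole slit plane to a holomorphic function.

By analytic continuation, this limit is an eigenvalue, and it is the dominant eigenvalue of Lemma 3 in both open half-planes. By continuity it has the least real part on the remaining segment too. So $g_1$ is superharmonic, nonnegative and not identically zero on the slit plane. It is therefore positive there. ∎

We can now couple the units. Suppose that all of them satisfy Lemma 4, put $\theta=\min(1,\theta_*/2)$, and let $v\le c\theta^k$. Following Hartogs' continuity principle, consider the analytic discs

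$$\mathcal H_s(\zeta)=H_0+\theta\zeta\,\hat n+s(1+\zeta^2)^kV,\qquad|\zeta|\le1,\quad0\le s\le1. \tag{8}$$

The physical Hamiltonian is $\mathcal H_1(0)$.

On the circle $|\zeta|=1$ we have $|1+\zeta^2|=2|{\rm Re}\,\zeta|$, so (6) applies except at $\zeta=\pm i$. At those two points the units decouple and Lemma 4 applies. By compactness, $g_1\ge g_*>0$ on the circle for all $s$.

The set of $s$ for which $g_1>0$ on the closed disc is open, and it contains 0 by Lemmas 3 and 4. On this set the minimum principle gives $g_1\ge g_*$ throughout the disc, so the set is also closed. It therefore contains $s=1$.

All the $g_i$ are then superharmonic in $\zeta$ at $s=1$. Averaging (6) over the circle gives, for the spectrum of $H_0+V$,

$$\sum_{j=1}^i(E_j-E_0)\ge\frac\theta\pi\,\nu_i\qquad\text{for all }i. \tag{9}$$

Since $e^{-\beta E}$ is convex and decreasing, these inequalities imply by majorization that

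$${\rm Tr}\,e^{-\beta(H_0+V-E_0)}\le{\rm Tr}\,e^{-\beta\theta\hat n/\pi}=\big(1+e^{-\beta\theta/\pi}\big)^N. \tag{10}$$

For units with spin gap $\Delta$, Eq. (3) supplies the hypothesis of Lemma 4 with $\xi=1/\Delta$ and $A_0=C$. This proves Theorem 2.

We return to the ladders, which are units with $d=1$ after a fixed rescaling of the energy. We have $s_{r,1}+s_{r,2}=\pm2D_r$, and all $G_{12}\ge0$ by (7). The autocorrelation of each spin is thus at most $4e^{-(E_--E_0)t}$, so the spin gap is at least $E_--E_0$. For $J\le0.98$, Theorem 1 now follows from Lemma 1 and Theorem 2.

For $0.98\le J\le1$ we must remove the logarithm in Lemma 2. We do so by the principle that local perturbations act locally [20]. Theorem 2 with $V=0$ gives every ladder of Lemma 2 a full gap of at least $c/\ln^4(2L)$. This remains true when the two exceptional couplings tend to zero.

Take two points $(x,t)$ and $(y,0)$ at a large distance $R$, with $t\ge0$. Choose a Schwartz function $\int\chi(u)e^{iuE}du$ that equals $e^{-E}$ for $E\ge0$. Then

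$$G_{12}=\int\chi(u)\,\langle s_x\,e^{ituH}s_y\,e^{-ituH}\rangle\,du .$$

Drop $|u|>R$ and apply the Lieb–Robinson bound [10]. Up to an error smaller than any power of $1/R$, $G_{12}$ is the expectation of an operator $O$ with $\|O\|\le C$, supported within distance $R'=CR^2$ of $y$. The same $O$ serves for every segment of the ladder containing this region.

Let $\Lambda_j$, $j\ge1$, be the part of the ladder within distance $2^jR'$ of $y$. We pass from $\Lambda_j$ to $\Lambda_{j+1}$ by switching on at most two couplings $J_r$, and the gap stays above $\Gamma_j=c/\ln^4(2^jR')$ on the way.

By first-order perturbation theory, the derivative of $\langle O\rangle$ along this path is a sum of time integrals of connected correlations between $O$ and the switched bonds. Equation (3) bounds it by

$$CR'\,\Gamma_j^{-1}\exp(-c\,\Gamma_j2^jR').$$

The sum over $j$ is smaller than any power of $1/R$. In $\Lambda_1$ itself, Lemma 2 and (3) give $G_{12}\le Ce^{-cR/\ln^2R}$.

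Hence $G_{12}\le C(1+R)^{-6}$, uniformly in $L$ and $J$. Lemma 4 applies with $\xi=1$ and an absolute constant $A_0$, and (10) completes the proof of Theorem 1.

Let us compare with the predictions of Ref. [1]. By Theorem 1, no excitation lies below $\gamma J_\perp$ at any wavevector, so there are no nodes at weak coupling. The critical value of $|J'_\perp|$ is at least a fixed fraction of $J_\perp$. This holds for both signs, and also for the frustrated ferromagnetic bonds proposed for SrCu$_2$O$_3$ [2].

For the magnetic response, let $V$ be rotation invariant with $v\le c_kJ_\perp/2$, and add a uniform field $-h\sum_xS^z_x$ with $0<h\le c_kJ_\perp/2$. Theorem 1 applies up to the field $2h$. The ground state stays unique as $V$ and the field are switched on, so it keeps total $S^z=0$ and $E_0$ does not depend on the field.

Let $Z_T(h)$ be the partition function and $m$ the magnetization per spin. Convexity gives $\beta hNm\le\ln Z_T(2h)-\ln Z_T(h)$. Using (2) and $Z_T(h)\ge e^{-\beta E_0}$, we obtain at low temperature

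$$m(T,h)\le\frac Th\,e^{-\gamma J_\perp/T},\qquad \frac1T\int_0^T\frac{\partial m}{\partial h}\,dh\le\frac1T\,e^{-\gamma J_\perp/T}. \tag{11}$$

The susceptibility averaged over fields up to $T$ is thus exponentially small, whereas nodes would make this average linear in $T$.

The results have three limitations. We have not evaluated $c_k$, so we do not certify a particular value such as $J'_\perp=0.01J$. Equation (11) bounds a field average, not the susceptibility exactly at $h=0$. Finally, although $J$ may slightly exceed $J_\perp$ (the excess can be put into $V$), for weaker rungs Theorem 2 takes the single-ladder gap as a hypothesis. It then allows any two-spin coupling with $v\le c\Delta^4/J^3$, an exponent we do not expect to be optimal.

In conclusion, the threshold left open in Ref. [1] is strictly positive for $J_\perp\ge J$, including the isotropic ladders considered there. The weak-coupling nodes are an artifact of the mean-field approximation. More generally, the zero-field gap of a bipartite Heisenberg antiferromagnet is stable in any dimension, although the Hamiltonian is not frustration free and the perturbation may break every symmetry.

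**References**

[1] M. Azzouz, B. Dumoulin and A. Benyoussef, *Incommensurate nodes in the energy spectrum of weakly coupled antiferromagnetic Heisenberg ladders*, arXiv preprint (1996).

[2] S. Gopalan, T. M. Rice and M. Sigrist, Phys. Rev. B **49**, 8901 (1994).

[3] M. Matsumoto, C. Yasuda, S. Todo and H. Takayama, Phys. Rev. B **65**, 014407 (2001).

[4] T. Kennedy and H. Tasaki, Commun. Math. Phys. **147**, 431 (1992); D. A. Yarotsky, *ibid.* **261**, 799 (2006); S. Michalakis and J. P. Zwolak, *ibid.* **322**, 277 (2013).

[5] OpenAI, *The periodic spin-one Haldane gap*, preprint (2026).

[6] S. Lu, arXiv:2611.11049.

[7] T. Grover, arXiv:2611.07400.

[8] C. Rayudu and J. Takahashi, arXiv:2607.10765; S. Bravyi, D. Gosset, Y. Liu and B. Wong, arXiv:2607.14401.

[9] E. Lieb and D. Mattis, J. Math. Phys. **3**, 749 (1962).

[10] B. Nachtergaele and R. Sims, Commun. Math. Phys. **265**, 119 (2006); M. B. Hastings and T. Koma, *ibid.* **265**, 781 (2006).

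[11] H. V. Kruis, I. P. McCulloch, Z. Nussinov and J. Zaanen, Phys. Rev. B **70**, 075109 (2004).

[12] M. Lis, Commun. Math. Phys. **331**, 1071 (2014).

[13] T. Asano, J. Phys. Soc. Jpn. **29**, 350 (1970); M. Suzuki and M. E. Fisher, J. Math. Phys. **12**, 235 (1971).

[14] A. Marcus, D. Spielman and N. Srivastava, Ann. Math. **182**, 327 (2015).

[15] C. Earle and R. Hamilton, Proc. Symp. Pure Math. **16**, 61 (1970). For spectral gaps from complex contractions, see H. H. Rugh, Ann. Math. **171**, 1707 (2010).

[16] O. Penrose and J. L. Lebowitz, Commun. Math. Phys. **39**, 165 (1974).

[17] E. Vesentini, Boll. Un. Mat. Ital. **1**, 427 (1968).

[18] J. Jiang and C. M. Newman, arXiv:2210.03602.

[19] P. Brändén, Adv. Math. **216**, 302 (2007).

[20] S. Bachmann, S. Michalakis, B. Nachtergaele and R. Sims, Commun. Math. Phys. **309**, 835 (2012).
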